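# Witten's conjecture without gluing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Witten's formula relating the Donaldson and Seiberg–Witten invariants for every smooth four-manifold of simple type with $b^+>1$. The previous general proof assumes a hypothesis on gluing maps for SO(3) monopoles. Ours uses no gluing maps. We also prove the superconformal simple type conjecture. For $b_1=0$, with no simple type assumption, we show that the Seiberg–Witten invariants determine the Donaldson invariants, and we prove the leading term of the Moore–Witten formula.

## 1. Introduction

Unless stated otherwise, $X$ is a closed, connected, oriented, smooth four-manifold with $b^+>1$ and $b^+-b_1$ odd, equipped with a homology orientation. Put
$$\chi_h=\tfrac14(\chi+\sigma),\qquad c_1^2=2\chi+3\sigma,\qquad c=\chi_h-c_1^2 .$$
We identify $H_2$ with $H^2$ and write intersection numbers as products. The Donaldson invariants $D^w$ on $\mathrm{Sym}(H_0\oplus H_2)$ are normalized as in [KM1], and $x$ is the point class.

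For $K\in H^2(X;\mathbb Z)/\text{torsion}$, let $SW(K)$ be the sum of the Seiberg–Witten invariants of the spin$^c$ structures with first Chern class $K$. Their moduli spaces have dimension $2k(K)$, where $k(K)=(K^2-c_1^2)/8$. We say $X$ has *SW simple type* if every positive-dimensional moduli space is rationally null-homologous in the space of irreducible configurations. For $b_1=0$ this is the usual condition. For $N\ge0$ set
$$\mathcal W^w_N(h)=2^{2-c+8N}\,e^{h^2/2}\sum_{k(K)=N}(-1)^{(w^2+Kw)/2}SW(K)\,e^{Kh}.$$
Witten [W] conjectured that $\mathcal W^w_0$ is the Donaldson series of any manifold of simple type.

### Previous results

The conjecture is known unconditionally for special classes of manifolds. These include elliptic surfaces and their blow-ups and rational blow-downs (Fintushel–Stern [FS3]). They also include projective surfaces, with Mochizuki's definition of the invariants (Göttsche–Nakajima–Yoshioka [GNY]).

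For general $X$, Pidstrigach and Tyurin [PT] proposed localizing on the moduli space of SO(3) monopoles. The difficulty is that Seiberg–Witten moduli spaces occur in lower strata of its Uhlenbeck compactification. Feehan and Leness [FL4] obtained a cobordism formula *under the hypothesis* that their local gluing maps parametrize neighborhoods of these strata.

From that formula, Witten's conjecture was deduced for a restricted class of manifolds in [KM2], and for manifolds that are abundant or have $c\le3$ in [FL5]. It was then deduced for all manifolds of simple type with $b_1=0$, together with the superconformal simple type conjecture, in [FL6, FL7]. All these results carry the gluing hypothesis (see [FL7, Corollary 1.3]), and I know of no proof of it.

### New results

**Theorem 1 (Witten's conjecture).** *If $X$ has SW simple type, then $D^w((x^2-4)z)=0$ for all $w$ and $z$, and*
$$D^w\big((1+\tfrac x2)e^h\big)=\mathcal W^w_0(h).$$

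This removes the gluing hypothesis and also the assumption $b_1=0$. The next theorem gives the leading term of the formula predicted by Moore and Witten [MW] beyond simple type. As far as I know, it had not been proved even conditionally.

**Theorem 2.** *Let $b_1=0$, and let $N\ge0$ be such that $SW(K)=0$ whenever $k(K)>N$. Then $D^w((x^2-4)^{N+1}z)=0$ for all $w$ and $z$, and*
$$D^w\big((x^2-4)^N(1+\tfrac x2)e^h\big)=\mathcal W^w_N(h).$$
*In particular, $X$ has Kronheimer–Mrowka simple type if and only if $SW(K)=0$ whenever $k(K)>0$. All Donaldson invariants vanish if and only if all $SW(K)$ vanish.*

**Theorem 3.** *If $b_1=0$, the Donaldson invariants are determined by the intersection form and the function $SW$, through the universal formula (6.2).*

**Theorem 4 (conjectured by Mariño, Moore and Peradze [MMP]).** *Let $X$ have SW simple type and $\chi_h\neq1$; the latter is automatic if $b_1=0$. For characteristic $w$, the series $\sum_K(-1)^{(w^2+Kw)/2}SW(K)e^{Kh}$ vanishes to order at least $c-2$ at $h=0$. Hence, if there are $b\ge1$ classes up to sign with $SW(K)\ne0$, then $c_1^2\ge\chi_h-2b-1$.*

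We do not prove the gluing hypothesis itself, nor the lower-order terms of the Moore–Witten formula.

### Method

The contribution of a fixed locus of a circle action can be defined without describing a neighborhood of it (§2). We add an auxiliary field $q$ to the monopole equations, which fixes the gauge away from the bubbles. This lets us deform the equations freely, and splits each contribution into a Seiberg–Witten invariant and an invariant $Z$ defined for all closed oriented four-manifolds (§§4–5).

The main step is to show that $Z$ satisfies a cut-and-paste relation (§6). Among $\ell+1$ parallel copies of a hypersurface, one misses all $\ell$ bubbles. Along that copy the two ways of pasting can be identified by a rotation, as in Bauer's connected sum theorem [Ba]. Bordism then makes $Z$ universal, and three examples determine the part we need (§7). The rational differential used there, and the treatment of its extra pole, are adapted from [GNY].

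## 2. Residues on singular circle spaces

We use rational Čech cohomology and covering dimension. Let $\mathbb T$ be the circle and $t$ the Euler class of its standard representation.

A *$d$-cycle* is a locally compact separable metric $\mathbb T$-space $M$ with the following structure:

- the action is free outside the fixed set $F$;
- an invariant open set $M^\circ\subset M\setminus F$ is a smooth oriented $d$-manifold with smooth action;
- $\dim\big(M\setminus(F\cup M^\circ)\big)\le d-2$.

Nothing is assumed about how these pieces fit together. The last condition gives
$$H^{d-1}_c((M\setminus F)/\mathbb T)=H_c^{d-1}(M^\circ/\mathbb T),$$
so classes in this group can be integrated. Composing with the connecting homomorphism defines
$$\operatorname{Res}_M:\ H^*_{\mathbb T,c}(F)=H_c^*(F)[t]\longrightarrow\mathbb Q .$$
It vanishes outside degree $d-2$. We fix signs by $\operatorname{Res}_{\mathbb C}(1)=1$.

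**Lemma 2.1.**

*(a) $\operatorname{Res}_M(\alpha)$ depends only on an invariant neighborhood of the support of $\alpha$. It vanishes if $M$ is compact and $\alpha$ extends to $M$.*

*(b) Let $M'$ be the zero set of an equivariant section of an oriented vector bundle, smooth and transverse on $M^\circ$. Suppose $M'$ is a cycle with manifold part $M'\cap M^\circ$. Then $\operatorname{Res}_{M'}(\alpha)=\operatorname{Res}_M(\alpha\,\mathrm{Th})$, where $\mathrm{Th}$ is the pulled-back Thom class.*

*(c) If $B$ is an oriented manifold with trivial action, $\operatorname{Res}_{B\times M}$ is integration over $B$ followed by $\operatorname{Res}_M$.*

*(d) If $\dim F\le d-2$, there is a unique $\mathbb Q[t^{\pm1}]$-linear map $\oint_M:H_c^*(F)[t^{\pm1}]\to\mathbb Q[t^{\pm1}]$ of degree $-d$ whose $t^{-1}$-coefficient is $\operatorname{Res}_M$. It is multiplicative for products of such cycles.*

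*Proof.* Parts (a) and (c) follow from naturality and exactness. In (b), multiplication by the Thom class commutes with the connecting homomorphisms, and it preserves integrals on the manifold parts.

In (d), existence and uniqueness hold because $H^*_c(F)$ lies in degrees at most $d-2$. The space $M$ now has a fundamental class. It therefore has an equivariant integral $\int_M:H^*_{\mathbb T,c}(M)\to\mathbb Q[t]$, which is multiplicative.

Let $\alpha$ have degree $d-2$. For large $m$, the class $t^m\alpha$ extends to some $\tilde\alpha\in H^*_{\mathbb T,c}(M)$, since $t$ is nilpotent on the free part. By (b) and Stokes' theorem,
$$\operatorname{Res}_M(\alpha)=\operatorname{Res}_{M\times\mathbb C^m}(t^m\alpha)=\big\langle\tilde\alpha,[(M\times S^{2m-1})/\mathbb T]\big\rangle .$$
The right side is the coefficient of $t^{m-1}$ in $\int_M\tilde\alpha$. Thus $\oint_M\alpha=t^{-m}\int_M\tilde\alpha$, and multiplicativity follows. ∎

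## 3. The space of SO(3) monopoles

Call $w$ *good* if it is odd on some spherical class. This excludes flat connections. Call $(w,\Lambda,\delta)$ *admissible* if $w$ is good, $w-\Lambda\equiv w_2(X)\pmod 2$, $\delta\ge0$, $\delta\equiv-w^2-3\chi_h\pmod4$, and
$$n:=\tfrac14(\Lambda^2+c+4\chi_h-\delta)>0 .$$
The congruence on $\delta$ is equivalent to $n\in\mathbb Z$. Put
$$\ell(K)=\tfrac14\big(\delta+(K-\Lambda)^2+3\chi_h\big),\qquad \varepsilon(K)=(-1)^{(w-\Lambda+K)^2/4}=(-1)^{(\sigma+K(w-\Lambda))/2}.$$

Choose a spin$^c$ structure $W$ with $c_1(W^+)=\Lambda-w$. Choose a U(2) bundle $E$ with $c_1(E)=w$ and $p_1(\mathfrak{su}E)=-\delta-3\chi_h$. Fix connections on $\det W^+$ and $\det E$. The SO(3) monopole equations, for a connection $A$ on $E$ and a section $\Phi$ of $W^+\otimes E$, are
$$F_A^+=\tau(\Phi\Phi^*)_{00},\qquad D_A\Phi=0. \tag{3.1}$$
Here $F_A$ is the trace-free curvature, $\Lambda^+$ is identified with $\mathfrak{su}(W^+)$, and $\tau$ is an automorphism of $\Lambda^+$ near the identity. The operator $D_A$ is the Dirac operator plus Clifford multiplication by a fixed complex one-form. Gauge transformations have determinant one.

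Let $\mathbf M$ be the space of all ideal solutions $([A,\Phi],\mathbf p)$ with the Uhlenbeck topology. Here $\mathbf p\in\mathrm{Sym}^jX$, and $c_2(E)$ is lowered by $j$. The circle $\mathbb T=S^1/\pm1$ acts by scaling $\Phi$. We use the following facts, which hold for generic parameters and do not depend on the gluing hypothesis. See [FL1], [Fe], [FL2, §§2–3] and [FL3, §2], and also [Te].

- **(M1)** $\mathbf M$ is compact. Solutions with $A$ irreducible and $\Phi\ne0$ are regular. At level $j$ they form a manifold of dimension $2\delta+2n-6j$, and $\mathbb T$ acts freely on it.
- **(M2)** All other points are fixed. The fixed set is the disjoint union of the space $\bar M^{\rm asd}$ of ideal instantons and finitely many spaces $M_{\mathfrak s}\times\mathrm{Sym}^{\ell(K)}X$, where $K=c_1(\mathfrak s)$. Here $M_{\mathfrak s}$ consists of split solutions on $L_1\oplus L_2$ with $0\ne\Phi\in\Gamma(W^+\otimes L_1)$. It is a compact regular moduli space computing the Seiberg–Witten invariant of $\mathfrak s=W\otimes L_1$.
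- **(M3)** Donaldson's orientation for $w$ orients the monopole moduli spaces. At a split solution it differs by $\varepsilon(K)$ from the product of the Seiberg–Witten orientation and the complex orientation of the normal directions.

The non-fixed part of level $j$, including the points $\mathbf p$, has codimension $2j$. So $\mathbf M$ is a compact $(2\delta+2n)$-cycle.

Let $H$ be a line bundle with $c_1(H)=h$. Let $h^{(\ell)}$ be the first Chern class of the line bundle on $\mathrm{Sym}^\ell X$ with fiber $\bigotimes_{p\in\mathbf p}H_p^{\pm1}$. The sign is universal; it is fixed by the next proof and plays no further role. Let $\mathbb L_1,\mathbb L_2$ be the universal line bundles on $M_{\mathfrak s}\times X$.

**Lemma 3.1.** *There is a class $\mu(h)\in H^2_{\mathbb T}(\mathbf M)$ with $\langle\mu(h)^\delta,[\bar M^{\rm asd}]\rangle=D^w(h^\delta)$, whose restriction to $M_{\mathfrak s}\times\mathrm{Sym}^\ell X$ is*
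$$-\tfrac14\big(c_1(\mathbb L_1^{-1}\mathbb L_2)+t\big)^2/h+h^{(\ell)}.$$

*Proof.* Let $p(A)$ be the Chern–Weil form of $-p_1$. The measure $\nu=p(A)+4\sum_{p\in\mathbf p}\delta_p$ is weakly continuous on $\mathbf M$.

Chern–Simons theory [Fr] assigns a line $\mathcal L_\Sigma(A)$ to each surface $\Sigma$. In families it has first Chern class $-p_1/[\Sigma]$. A 3-chain $C$ from $\Sigma$ to $\Sigma'$ gives an isomorphism $cs_C(A):\mathcal L_\Sigma\to\mathcal L_{\Sigma'}$. This depends only on $A$ near $C$, is multiplicative in $C$, and satisfies $cs_{\partial\Omega}=\exp(2\pi i\int_\Omega p(A))$.

Choose generic real analytic sections $s_j$ of $H$, with zero sets $\Sigma_j$, so that the open sets $U_j=\{\mathbf p\cap\Sigma_j=\emptyset\}$ cover $\mathbf M$. Then $\mathcal L_{\Sigma_j}$ is an equivariant line bundle on $U_j$. Let $\theta$ be a branch of $\pm\arg(s_j/s_k)/2\pi$, cut along a level set $C$. This $C$ is a 3-chain from $\Sigma_j$ to $\Sigma_k$. On $U_j\cap U_k$ put
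$$g_{jk}=cs_C(A)\exp\Big(2\pi i\int_X\theta\,d\nu\Big).$$
Choose the sign so that changing $C$ by $\partial\Omega$ changes $\theta$ by $-1_\Omega$. The atoms of $\nu$ are integers, so $g_{jk}$ does not depend on the cut. Taking the cut disjoint from $\mathbf p$ shows that $g_{jk}$ is continuous.

On a triple overlap the three branches sum to an integer-valued function, whose jump locus is the sum of the three cuts. The same cancellation gives the cocycle condition. Let $4\mu(h)$ be the equivariant first Chern class of the resulting line bundle.

On $M_{\mathfrak s}\times\mathrm{Sym}^\ell X$, the function $g_{jk}$ is the product of a factor depending on $A$ and the factor $\prod_{p\in\mathbf p}e^{8\pi i\theta(p)}$. This gives the stated restriction.

On $\bar M^{\rm asd}$, the Donaldson invariant counts common zeros of generic sections of powers of $\mathcal L_{\Sigma_1},\dots,\mathcal L_{\Sigma_\delta}$, suitably normalized. Rescale these sections so that they extend by zero outside the $U_j$. The usual dimension count [DK, §9.2] shows that this creates no new common zeros. So the count equals the cohomological pairing. ∎

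The component $\bar M^{\rm asd}$ contributes $2^{n-1}D^w(h^\delta)$ to $\operatorname{Res}_{\mathbf M}(\mu(h)^\delta t^{n-1})$, as in [FL3, Proposition 3.29]. Indeed, $\mu(h)^\delta$ restricts there to a top-degree class, so it is a combination of point classes in the top stratum. Transverse to that stratum, the Kuranishi model is the zero set of an $S^1$-equivariant map $\mathbb C^{n+r}\to\mathbb C^r$, modulo $\pm1$. The standard representation of $S^1$ has Euler class $t/2$. By Lemma 2.1(a)–(c), applied with $S^1$ before dividing by $\pm1$, each point contributes $2^{n-1}$.

Write $\operatorname{Res}_{\mathfrak s}$ for the contribution of $M_{\mathfrak s}\times\mathrm{Sym}^\ell X$. Lemma 2.1(a) now gives
$$D^w(h^\delta)=-2^{1-n}\sum_{\mathfrak s}\operatorname{Res}_{\mathfrak s}\big(\mu(h)^\delta t^{n-1}\big). \tag{3.2}$$

## 4. A local invariant

In this section $X$ is any closed oriented four-manifold, possibly disconnected. Fix a spin$^c$ structure $W$, a split bundle $E_0=L_1\oplus L_2$, and an integer $\ell\geq0$.

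### 4.1 The augmented equations

A *background* consists of:

- a metric, a connection on $\det W^+$, and a complex one-form, which together define $D_A$;
- an endomorphism $\tau$ of $\Lambda^+$ with nonnegative symmetric part;
- a split connection $A_0$ on $E_0$ and a spinor $\psi\in\Gamma(W^+\otimes L_1)$.

No equation is imposed, so the space of backgrounds is contractible.

Let $E$ be a U(2) bundle with $\det E=\det E_0$. The nonnegative multiples of determinant-one isometries $E_0\to E$ form a real vector bundle of rank four. Restriction to $L_1$ identifies it with $\mathrm{Hom}(L_1,E)$.

A *configuration* is a triple $\xi=(A,\Phi,q)$, where $A$ and $\Phi$ are as before and $q$ is a section of this bundle, not identically zero on any component. The gauge group acts freely on configurations. The *vacuum* is $\xi_0=(A_0,\psi,1)$. Set
$$\mathfrak S(\xi)=\big(F_A^+-\tau(\Phi\Phi^*)_{00},\ D_A\Phi,\ \nabla^*\nabla q\big),$$
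where $\nabla$ is induced by $A$ and $A_0$.

Let $\hat q$ be $q$ times a smooth positive function of $|q|^2$, and let $f$ be a smooth function of $|q|^2$. Choose them so that $\hat q=q/|q|$ and $f=\log|q|$ where $|q|\ge\frac12$. Define
$$u=(a,\phi,f)=\big((\hat q^*\nabla\hat q)_{\mathfrak{su}},\ \hat q^*\Phi-\psi,\ f\big),\qquad T_q(p_1,p_2,p_3)=(\hat qp_1\hat q^*,\ \hat qp_2,\ qp_3).$$
Here $u$ and $p$ are sections of the fixed bundles
$$\mathcal U=(\Lambda^1\otimes\mathfrak{su}E_0)\oplus(W^+\otimes E_0)\oplus\mathbb R,$$
$$\mathcal V=(\Lambda^+\otimes\mathfrak{su}E_0)\oplus(W^-\otimes E_0)\oplus(\mathbb R\oplus\mathfrak{su}E_0).$$
The section $u$ is gauge invariant. Where $|q|>\frac12$, we can take the gauge $\hat q=1$, and then $\xi=(A_0+a,\psi+\phi,e^f)$. In that region
$$\mathfrak E(u):=T_q^{-1}\mathfrak S(\xi)-\mathfrak S(\xi_0)=\mathcal Du+\text{a quadratic expression in }(a,\phi,df). \tag{4.1}$$
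The linear operator $\mathcal D$ is elliptic, with leading part $(d^+a,\ D\phi,\ \Delta f+d^*a)$.

An element $\lambda^2\in\mathbb T$ acts on gauge classes by
$$(A,\Phi,q)\mapsto\big(A,\ \lambda\Phi,\ q\,\mathrm{diag}(\lambda,\lambda^{-1})\big).$$
The induced action on $\mathcal U$ and $\mathcal V$ is that of $\mathrm{diag}(1,\lambda^2)$. It has only the weights $0$ and $1$.

A *system* over an oriented manifold $B$ consists of the following data, depending smoothly on $b\in B$.

1. A family of backgrounds, on line bundles $\mathbb L_1,\mathbb L_2$ over $B\times X$.
2. A finite-dimensional representation $V$ with weights $0$ and $1$, and equivariant linear maps $e_b:V\to C^\infty(\mathcal V)$.
3. A closed set $\Gamma\subset B\times X$ and an equivariant *coupling* $\Xi(u)$ supported in $\Gamma$. This is a polynomial in $(a,\phi,f,df)$ with smooth coefficients and no constant term. If $\Gamma_b$ contains several copies of one region, $\Xi$ may mix the values at corresponding points.
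4. A smooth equivariant *perturbation* $P_b:V\times L^2_{-3}(\mathcal U)\to C^\infty(\mathcal V)$. It is bounded in every $C^r$, locally uniformly in $(b,v)$, and it vanishes with its first derivative at $\mathbb T$-fixed points.

The base $B$ will be compact, or a compact manifold times $\mathbb R^m$. In the second case the backgrounds, $e$ and $\Xi$ depend on $\mathbb R^m$ only through cutoff functions. The equation of the system is
$$\mathfrak S(\xi)=T_q\big(\mathfrak S(\xi_0)+e(v)+\Xi(u)+P(v,u)\big). \tag{4.2}$$

Let $\mathcal M$ be the set of ideal solutions $(b,v,[\xi],\mathbf p)$, with $\mathbf p\in\mathrm{Sym}^jX$ and total Chern number $c_2(E)=c_2(E_0)+\ell-j$. We require that $\mathbf p\cap\Gamma_b=\emptyset$ and that $|q|>\frac12$ on $\Gamma_b$.

Give $\mathcal M$ the Uhlenbeck topology [DK, §4.4]. Thus $(b,v)$ converges, the measures $|F_A|^2+8\pi^2\sum\delta_p$ converge weakly, and the fields converge smoothly modulo gauge away from the limiting $\mathbf p$. We also require the $L^2$ norms of $\Phi$ and $q$ to converge. The points $(b,0,[\xi_0],\mathbf p)$ form the *vacuum locus* $S$, which is an open subset of $B\times\mathrm{Sym}^\ell X$.

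### 4.2 Compactness and transversality

**Lemma 4.1.** *The space $\mathcal M$ is locally compact, and $u:\mathcal M\to L^1\subset L^2_{-3}$ is continuous.*

*Proof.* Take a sequence in a small neighborhood of a point of $\mathcal M$. Then $(b,v)$ and the $L^2$ norms of $\Phi,q$ are bounded. On a fixed open set containing the $\Gamma_b$, there are no bubbles, $|q|>\frac12$, and $u$ is bounded in $C^1$. So the right side of (4.2) is $T_q(p)$ with $p$ uniformly bounded.

The third equation and Kato's inequality give $\Delta|q|\le C|q|$. Hence $q$ is bounded in $L^\infty$ and $\nabla q$ is bounded in $L^2$.

The first two equations give $|D_A\Phi|\le C$ and $\langle F_A^+\Phi,\Phi\rangle\ge-C|\Phi|^2$. Pairing the Weitzenböck formula with $g\Phi$, for a function $g\ge0$, yields
$$\int\langle dg,d|\Phi|^2\rangle\le C\int(1+|\Phi|^2)(g+|dg|).$$
Moser iteration, with $g$ a power of $1+|\Phi|^2$, bounds $\Phi$ in $L^\infty$. Thus $F_A^+$ is bounded in $L^\infty$, and the energy is bounded by the Chern–Weil formula.

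On a ball of small energy, Coulomb gauge and the bound on $F_A^+$ give interior $L^p_1$ bounds on $A$ for all finite $p$. The equations then bound all derivatives; near $\Gamma_b$ we bootstrap using (4.1). So a subsequence converges smoothly off a finite set. Since $u$ is bounded in $L^2$, it converges in $L^1$. Hence $P(v,u)$ converges, and the limit solves (4.2) off the finite set.

A finite-energy connection on a punctured four-ball extends, after a gauge transformation, to an $L^2_1$ connection [U]. In Coulomb gauge the bound on $F_A^+$ makes it $L^p_1$. The bounded fields $\Phi,q$ solve their equations weakly across the puncture, so the limit is smooth by elliptic regularity.

Finally, $F_A^+$ does not concentrate. The energy lost at a point therefore equals the Chern–Weil mass lost there, which lies in $8\pi^2\mathbb Z$. The limit is thus a point of $\mathcal M$. ∎

From now on we shrink $\mathcal M$ to an invariant neighborhood of $S$ whenever convenient. Near $S$ we have $j\le\ell$. On the bottom stratum $j=\ell$ no energy can concentrate, so there $u$ is small in $C^\infty$.

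**Lemma 4.2.** *For every solution, $q\ne0$ almost everywhere. Near $S$, a solution with $(v,u)$ fixed by $\mathbb T$ lies in the bottom stratum.*

*Proof.* We have $\nabla^*\nabla q=qp_3$ with $p_3$ smooth. By Aronszajn's theorem, $q$ vanishes to finite order at each point. Choose local coordinates so that its leading Taylor term is nonzero on each axis. Then $q$ has isolated zeros of finite order along all nearby coordinate lines. This proves the first claim.

If $u$ is fixed, then $J=q\,\mathrm{diag}(i,-i)\,q^{-1}$ is $A$-parallel where $q\neq0$. Near a zero on a coordinate line, write $q=r^mq_1$ with $q_1\ne0$. This shows that $J$ extends smoothly along the line. Hence $J$ is weakly parallel on $X$, and so it is smooth.

It follows that $F_A=\omega J$, where $\omega$ is a closed real two-form. Along a sequence converging to a point of $S$, the form $\omega$ is bounded in $L^2$ and $\omega^+$ is bounded in $L^\infty$. Hodge theory then bounds $\omega$ in $L^4$. So no energy concentrates, and $j=\ell$ eventually. ∎

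Thus the fixed set $F$ consists exactly of the solutions with $(v,u)$ fixed, and the action is free elsewhere.

Call a system *regular* if (4.2) is transverse at all non-fixed solutions near $S$, on every stratum, with $b$ counted as a variable. At such a solution, an equivariant bump perturbation can take any prescribed value. Since $q\ne0$ almost everywhere, the sections $T_q(p)$ are dense in $L^2$, so they span the cokernel. Apply the Sard–Smale theorem to a Banach space of rapidly convergent sums of these bumps. It shows that generic $P$ is regular. If a system is already regular over a closed invariant submanifold of $B\times V$, we may leave $P$ unchanged there.

Up to compact terms, the gauge-fixed linearization is triangular. Its diagonal entries are $d_A^*\oplus d_A^+$ and the complex-linear operators $D_A$ and $\nabla^*\nabla$. Each unit of $c_2$ raises the index by $8-2=6$. So the non-fixed part of stratum $j$ has dimension $d-2j$, where
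$$d=\dim B+\dim V+\operatorname{ind}\mathcal D+6\ell .$$
Donaldson's addition of instantons [Do, §3], [DK, §7.1.6] identifies orientations of the determinant line with those at the vacuum. We use it to orient the top stratum. Hence **a regular system defines a $d$-cycle.**

### 4.3 The class $z_\ell$

Call a system *ample* if, for each $b$, the linearization of (4.2) in $(v,u)$ at the vacuum is surjective. We can arrange this by enlarging $V$. The kernels then form an equivariant vector bundle $\mathcal K\to B$. It is orientable, since the relevant index is that of $d^*\oplus d^+$ plus complex and trivial summands. Enlarging $V$ again, we assume that $\mathcal K$ has even rank and a nonzero weight-one part.

Orthogonal projection of $(v,u)$ in $L^2$ defines a continuous equivariant map $\pi:\mathcal M\to\mathcal K$. By the inverse function theorem, it identifies the bottom stratum with a neighborhood of the zero section of $\mathcal K$ over $S$. It identifies $F$ with the weight-zero part of that neighborhood. In particular $\dim F\le d-2$.

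Let $\Theta=\pi^*\mathrm{Th}(\mathcal K)|_F$, a class supported on $S$. The space $S$ is an oriented rational homology manifold. So, for a regular ample system, Poincaré duality defines $z_\ell\in H^*(S)[t^{\pm1}]$ by
$$\int_S\gamma\,z_\ell=\oint_{\mathcal M}\gamma\,\Theta\qquad\text{for all }\gamma\in H_c^*(S). \tag{4.3}$$
This class has degree $-2\ell$. It does not depend on the orientation of $\mathcal K$, which enters (4.3) twice.

**Proposition 4.3.**

*(a) The class $z_\ell$ is the restriction to $S$ of a class on $B\times\mathrm{Sym}^\ell X$ that depends only on $W,\mathbb L_1,\mathbb L_2$.*

*(b) This class commutes with pullback along maps $B'\to B$.*

*(c) We have $z_0=1$. For $X\sqcup X'$, the class on $B\times\mathrm{Sym}^iX\times\mathrm{Sym}^jX'$ is $z_i(X)z_j(X')$.*

*Proof.* Suppose the restriction of a regular system to a closed submanifold of $B$ is regular. Then Lemma 2.1(b) says that $z_\ell$ restricts correctly.

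Next, enlarge $V$ to $V\oplus V'$. Extend $e$ by zero, and extend $P$ to a regular perturbation. The old cycle is cut out by $v'=0$, and $\Theta$ is multiplied by $\mathrm{Th}(V')$. By Lemma 2.1(b), $z_\ell$ is unchanged.

After such enlargements, any two systems with the same bundles and the same $\Gamma$ are the restrictions to $0$ and $1$ of a regular ample system over $B\times\mathbb R$. Its class lies in $H^*(S\times\mathbb R)[t^{\pm1}]$, so the two classes agree. In particular we may take $\Xi=0$. Lemma 2.1(a) then compares the system with one having $\Gamma=\emptyset$. This proves (a).

For (b), factor the map as a graph embedding $B'\to B'\times B$ followed by a projection, and use Lemma 2.1(b) and (c).

If $\ell=0$, then $\mathcal M$ is a neighborhood of the zero section of $\mathcal K$, so $z_0=1$. Finally, a regular ample system is transverse at its fixed points too. So the product of two such systems is a regular ample system for $X\sqcup X'$ over $B\times B$. Apply Lemma 2.1(d), and restrict to the diagonal using (b). ∎

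## 5. The contribution of a Seiberg–Witten moduli space

Return to the setting of §3, with $\ell=\ell(K)$. The points of $M_{\mathfrak s}$ form a family of backgrounds $(A_b,\psi_b)$ over $B=M_{\mathfrak s}$. Let $\mathcal N$ be the equivariant index bundle of the weight-one part of $\mathcal D$.

**Proposition 5.1.** *For every class $\alpha$,*
$$\operatorname{Res}_{\mathfrak s}(\alpha)=\varepsilon(K)\,[t^{-1}]\int_{M_{\mathfrak s}\times\mathrm{Sym}^\ell X}\frac{\alpha\,z_\ell}{e(\mathcal N)},$$
*where $e(\mathcal N)$ is the equivariant Euler class.*

*Proof.* Let $V_0=\mathbb C$, with trivial action, be the space of constant diagonal sections of $\mathbb R\oplus\mathfrak{su}E_0$. Take $\Gamma=\emptyset$ and $P=0$. Since $\mathfrak S(\xi_0)=0$, equation (4.2) says that $(A,\Phi)$ solves (3.1) and that
$$\nabla^*\nabla q=vq\qquad\text{in }\mathrm{Hom}(L_1,E).$$
Call the resulting space $\mathcal M_0$.

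The eigenvalues of this Laplacian are continuous on $M_{\mathfrak s}\times\mathbf M$. To see this, consider a convergent sequence. Normalized eigensections with bounded eigenvalues are uniformly bounded, by Kato's inequality. So they subconverge to eigensections of the limit with no loss of $L^2$ norm. Conversely, eigensections of the limit can be cut off near $\mathbf p$ with arbitrarily small change of Rayleigh quotient. The min-max principle now gives continuity.

At a vacuum the kernel is $\mathbb C$, because $c_1(L_1^{-1}L_2)\equiv w\pmod 2$ is nonzero. So near $S$ there is exactly one small eigenvalue, and it is simple. Since $\psi_b\ne0$, the $\mathbb T$-invariant function $\langle q\psi_b,\Phi\rangle_{L^2}$ is a coordinate on its eigenline.

Therefore, near $S$, the space $\mathcal M_0$ is equivariantly homeomorphic to an open subset of $M_{\mathfrak s}\times\mathbb C\times\mathbf M$. The homeomorphism is smooth on the top stratum. The system is regular, by (M1) and the simplicity of the eigenvalue. Let $\Theta_0$ be the Thom class of $S$ in the fixed set of $\mathcal M_0$. Lemma 2.1(c) gives
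$$\operatorname{Res}_{\mathfrak s}(\alpha)=\pm\operatorname{Res}_{\mathcal M_0}(\alpha\Theta_0).$$
Both orientations are obtained from the split bundle by adding instantons, and the equation for $(q,v)$ has complex-linear linearization. So the sign is the same as for $\ell=0$. By (M3) it is $\varepsilon(K)$.

The weight-zero part of the linearization at the vacuum is already surjective. Indeed, $M_{\mathfrak s}$ is regular, and $V_0$ covers the constants missed by $\Delta f+d^*a$. So adding a weight-one summand $\mathbb C^m$ to $V_0$ makes the system ample. Choose a regular perturbation that vanishes for $v\in V_0$. The new cycle $\mathcal M$ has the same fixed set as $\mathcal M_0$.

The weight-one part of $\mathcal K$ is $\mathcal N+\mathbb C^m$, so $\Theta=\Theta_0\,t^me(\mathcal N)$. By Lemma 2.1(b),
$$\operatorname{Res}_{\mathcal M_0}(\alpha\Theta_0)=\operatorname{Res}_{\mathcal M}(\alpha\Theta_0t^m)=[t^{-1}]\oint_{\mathcal M}\frac{\alpha\,\Theta}{e(\mathcal N)} .$$
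Now apply (4.3). ∎

## 6. Cutting and pasting

Let $X$ be any closed oriented four-manifold with *data* $(W,L,H)$, consisting of a spin$^c$ structure and two line bundles. Put
$$K=c_1(W^+),\qquad \Lambda=K+c_1(L),\qquad h=c_1(H).$$
Over $\mathbb{CP}^k$ take the family $\mathbb L_1=\mathcal O(1)$, $\mathbb L_2=\mathcal O(-1)\boxtimes L$. Define
$$Z(X)=\sum_{\ell,k\ge0}y^\ell\eta^k\int_{\mathbb{CP}^k\times\mathrm{Sym}^\ell X}z_\ell\,e^{h^{(\ell)}}\Big|_{t=1}.$$
By Proposition 4.3 we may read $\eta$ as $c_1(\mathcal O(1))$. Moreover $Z\in1+y\mathbb Q[[y,\eta]]$ is a diffeomorphism invariant of manifolds with data, and it is multiplicative under disjoint union.

**Theorem 6.1.** *Let $X_-,X_-'$ have boundary $Y$, and let $X_+,X_+'$ have boundary $-Y$. Suppose all four carry data that agree along $Y$. Then*
$$Z(X_-\cup X_+)\,Z(X'_-\cup X'_+)=Z(X_-\cup X'_+)\,Z(X'_-\cup X_+).$$

*Proof.* Fix $k$ and $\ell\ge1$, and write $Z_{\ell,k}$ for the coefficient of $y^\ell\eta^k$.

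**Step 1: the manifolds.** Let $X_\emptyset$ consist of two copies of $(X_-\cup X_+)\sqcup(X_-'\cup X_+')$. It contains a neck made of four copies, or *sheets*, of $Y\times\text{interval}$. Choose backgrounds that agree on the four sheets. Choose disjoint closed *slabs* $G_0,\dots,G_\ell$, each consisting of the four copies of $Y\times\text{subinterval}$.

For $I\subset\{0,\dots,\ell\}$, form $X_I$ by cutting at the right end of each $G_i$ with $i\in I$ and regluing by the permutation $(12)(34)$. If $|I|$ is even, then $X_I\cong X_\emptyset$. If $|I|$ is odd, then $X_I$ consists of two copies of $(X_-\cup X'_+)\sqcup(X_-'\cup X_+)$. We shall prove
$$\sum_I(-1)^{|I|}Z_{\ell,k}(X_I)=0. \tag{6.1}$$
As $\ell$ and $k$ vary, this says that the two sides of the theorem have equal squares. Both have constant term $1$, so they are equal.

**Step 2: rotating the sheets.** The permutation is even. So there is a path $R(r)$ in SO(4) from the identity to its matrix, constant near both ends. Apply $R(r)$ to the four values of a section on $G_i$, where $r$ is the neck coordinate.

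Doing this for each $i\in I$ identifies the sections of $\mathcal U$ and $\mathcal V$ on $X_\emptyset$ with those on $X_I$. These identifications are linear, equivariant and $L^2$-isometric. The rotation commutes with the leading symbol of $\mathcal D$. By (4.1), the operator $\mathfrak E$ of $X_I$ therefore becomes
$$\mathfrak E_I=\mathfrak E_\emptyset+\sum_{i\in I}\Xi_i ,$$
where $\Xi_i$ is a coupling supported in $G_i$ and independent of $I$.

**Step 3: the systems.** Take $B=\mathbb{CP}^k\times\mathbb R^{\ell+1}$, with coordinates $s_0,\dots,s_\ell$ on the second factor. Let $\beta$ be a cutoff function equal to $1$ on $(-\infty,\frac25]$ and to $0$ on $[\frac35,\infty)$. On $X_I$ use
$$\Gamma=\bigcup_i\{s_i\le\tfrac35\}\times G_i,\qquad \Xi=\sum_{i\in I}\beta(s_i)\,\Xi_i .$$
Use the same $V$, $e$ and $P$ for all $I$, by means of Step 2. For large $V$ and generic $P$, all these systems are ample and regular. Call their cycles $\mathcal M_I$.

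Put $r_i=1-\beta(s_i)$ for $i\in I$, and $r_i=0$ otherwise. The linearization at the vacuum depends on $(I,s)$ only through $(r_i)$. So the kernel bundles are all pulled back from one bundle $\mathcal K$ over $\mathbb{CP}^k\times[0,1]^{\ell+1}$. Orient this bundle, and hence every $\mathcal M_I$.

Restrict each $\mathcal M_I$ to the open set where:

- (i) $s_i<\frac15$ for at least one $i$;
- (ii) whenever $s_i\le\frac35$, the vector of the four values of $f$ has norm less than $\log2$ throughout $G_i$.

**Step 4: the involutions.** Suppose $s_i<\frac25$. Then $G_i$ contains no bubbles, and $u$ determines the configuration on $G_i$. The equation there is
$$\mathfrak E_\emptyset(u)=e(v)+P(v,u),$$
whether or not $i\in I$. For $i\notin I$, rotate $u$ on $G_i$ and leave everything else unchanged. By (ii), the result is again a configuration with $|q|>\frac12$ on $G_i$, and it solves the equations on $X_{I\cup\{i\}}$.

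This gives an equivariant homeomorphism between the parts $\{s_i<\frac25\}$ of $\mathcal M_I$ and $\mathcal M_{I\cup\{i\}}$. It is smooth on the top stratum. Together with its inverse, it defines an involution $\iota_i$ on the part $\{s_i<\frac25\}$ of $\bigsqcup_I\mathcal M_I$. The $\iota_i$ commute, because the slabs are disjoint. They preserve $b$, $v$, $\mathbf p$ and $\pi$.

They also preserve the orientations of the $\mathcal M_I$. Indeed, $\iota_i$ is defined on all configurations satisfying (ii) on $G_i$, whether or not they are solutions. It intertwines the linearizations up to compact terms. So we may compare orientations after any deformation within this set.

Near $S$, the relative Chern number on each component of the complement of $G_i$ is nonnegative. We can therefore deform to the vacuum with $\ell$ standard instantons grafted into small balls outside $G_i$. There the orientation is, by definition, obtained from that of $\mathcal K$ by linear excision in those balls. That operation commutes with the rotation on $G_i$.

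**Step 5: cancellation.** Form $Q$ from $\bigsqcup_I\mathcal M_I$ by identifying points under $\iota_i$ whenever $s_i\le\frac15$. The quotient map $\varpi$ is proper, and it embeds each $\mathcal M_I$ as a closed subspace. In particular the neighborhoods of the vacuum loci can be shrunk compatibly. Let $F_Q$ be the fixed set of $Q$. Then $Q'=(Q\setminus F_Q)/\mathbb T$ has dimension at most $d-1$.

Choose functions $g_i$ of the neck coordinate, with values in $[0,1]$ and disjoint supports, such that $g_i=1$ on $G_i$. Put $m_i(\mathbf p)=\max_{p\in\mathbf p}g_i(p)$. The graph $\{s=m(\mathbf p)\}$ is a compact subset of the vacuum locus. It satisfies (i), because **$\ell$ points cannot meet $\ell+1$ disjoint supports.** Consider
$$\omega=e^{h^{(\ell)}}\cdot\mathrm{Th}\big(s-m(\mathbf p)\big)\cdot\pi^*\mathrm{Th}(\mathcal K).$$
By (4.3) and Proposition 4.3, $\oint_{\mathcal M_I}\omega$ equals $Z_{\ell,k}(X_I)$ at $t=1$.

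All the bundles and sections defining $\omega$ descend to $F_Q$. By naturality of the connecting homomorphism, (6.1) will follow if
$$\sum_I(-1)^{|I|}\int_{\mathcal M_I^\circ/\mathbb T}\varpi^*\gamma=0\qquad\text{for all }\gamma\in H_c^{d-1}(Q').$$

The open sets $\{s_i<\frac15\}$ cover $Q'$, and $H^d_c$ vanishes on every open subset of $Q'$. By Mayer–Vietoris, $\gamma$ is a sum of classes each compactly supported in one of these sets. On $\{s_i<\frac15\}$ we have $\varpi\circ\iota_i=\varpi$, and $\iota_i$ preserves orientation. So the terms for $I$ and $I\cup\{i\}$ cancel. ∎

**Corollary 6.2.** *There are universal series $a_1,\dots,a_8\in y\mathbb Q[[y,\eta]]$ such that*
$$\log Z=a_1\chi+a_2\sigma+a_3K^2+a_4K\Lambda+a_5\Lambda^2+a_6Kh+a_7\Lambda h+a_8h^2 .$$

*Proof.* Decompose a bordism of manifolds with data into handles. The data on each handle are standard, since a handle is a five-ball. Passing a handle of index $j$ replaces $S^{j-1}\times D^{5-j}$ by $D^j\times S^{4-j}$. By Theorem 6.1, this multiplies $Z$ by a factor $c_j$ that depends only on $j$.

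Clearly $c_0=Z(S^4)$. Cancelling pairs of handles show that $c_jc_{j+1}=1$. A handle of index $j$ changes $\chi$ by $2(-1)^j$. Hence $\log Z-\frac\chi2\log Z(S^4)$ is a homomorphism on
$$\Omega_4^{\mathrm{Spin}^c}(\mathbb{CP}^\infty\times\mathbb{CP}^\infty).$$
Rationally, this group is detected by $\sigma$ and the six products of $K,\Lambda,h$. ∎

Write $(\cdot)_\delta$ for the part of degree $\delta$ in $h$. Put
$$n'=-(K-\Lambda)^2-2\chi_h,\qquad n''=\tfrac18\big((2\Lambda-K)^2-\sigma\big).$$

**Theorem 6.3.** *Let $X$ be as in §1 with $b_1=0$, and let $(w,\Lambda,\delta)$ be admissible. Then*
$$\frac{D^w(h^\delta)}{\delta!}=-2^{1-n}\sum_K\varepsilon(K)\,SW(K)\,\big[y^{\ell(K)}\eta^{k(K)}\big]\left(\frac{e^{(1-2\eta)(K-\Lambda)h/2}\,Z}{(1-2\eta)^{n'}(1-\eta)^{n''}}\right)_{\!\delta}. \tag{6.2}$$
*The formula also holds for any $b_1$ if $X$ has SW simple type, with the sum taken over $k(K)=0$.*

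*Proof.* Both sides are polynomial in $h$, so we may take $h$ integral. Insert Proposition 5.1 into (3.2).

The bundle $\mathbb L_1$ is classified by the map from $M_{\mathfrak s}$ to the space of irreducible Seiberg–Witten configurations. That space is homotopy equivalent to $T^{b_1}\times\mathbb{CP}^\infty$. By Lemma 3.1 and Proposition 4.3, the whole integrand is pulled back from $T^{b_1}\times\mathbb{CP}^m\times\mathrm{Sym}^\ell X$ for large $m$. So a rationally null-homologous $M_{\mathfrak s}$ contributes zero.

If $b_1=0$ or $k=0$, the classifying map deforms to a map $M_{\mathfrak s}\to\mathbb{CP}^k$. Its degree is the Seiberg–Witten invariant. After absorbing $L_1$ into $W$, the family over $\mathbb{CP}^k$ is the one defining $Z$. There
$$\mu(h)=\tfrac12(t-2\eta)(K-\Lambda)h+h^{(\ell)},\qquad e(\mathcal N)=(t-2\eta)^{n'}(t-\eta)^{n''}.$$
Here $n'$ is the complex index of $d^*\oplus d^+$ on $L_1^{-1}L_2$, and $n''$ is that of the Dirac operator on $W\otimes L_2$. The integral is homogeneous in $t$, so we may set $t=1$. ∎

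## 7. Evaluating the terms with $k=0$

Let $k(K)=0$, so that $n=\ell+\frac12(c+K\Lambda-\delta)$. Put $y=e^{-2\theta}$ and $G=3+2\sinh^2\theta$. Define
$$R_K=G^{\,n-1}(2\sinh\theta)^{2-c}\tanh\theta\;e^{-K\Lambda\,\theta}\Big(\exp\big(-\tfrac12h^2+Kh\sinh\theta-\Lambda h\cosh\theta\big)\Big)_\delta .$$
This is a rational function of $y$:
$$2^{n-1}R_K=y^{-\ell}\,\frac{(1+4y+y^2)^{n-1}(1-y)^{3-c}}{1+y}\Big(\exp\tfrac12\big(-yh^2+(1-y)Kh-(1+y)\Lambda h\big)\Big)_\delta. \tag{7.1}$$
Set $R=\sum_{k(K)=0}\varepsilon(K)SW(K)R_K$.

**Lemma 7.1.** *For admissible $(w,\Lambda,\delta)$,*
$$-\operatorname*{res}_{y=0}R\,\frac{dy}y=(\mathcal W_0^w)_\delta-\operatorname*{res}_{\theta=0}R\,d\theta .$$
*The last term vanishes if $c\le3$.*

*Proof.* The symmetry $SW(-K)=(-1)^{\chi_h}SW(K)$ gives
$$\varepsilon(-K)SW(-K)=(-1)^c\varepsilon(K)SW(K).$$
Also $R_{-K}(-\theta)=(-1)^{c+1}R_K(\theta)$. Hence $R\,dy/y=-2R\,d\theta$ is invariant under $y\mapsto1/y$, and its residues at $0$ and $\infty$ agree.

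Its only other possible poles are $y=1$ and $y=-1$, that is, $\theta=0$ and $\theta=i\pi/2$. There is no pole at $\theta=0$ if $c\le3$. At $\theta=i\pi/2$ the pole is simple, with $G=1$, $\sinh\theta=i$ and $\cosh\theta=0$. Thus
$$-\operatorname*{res}_{\theta=i\pi/2}R_K\,d\theta=2^{2-c}\,i^{\,\delta-c-K\Lambda}\big(e^{h^2/2+Kh}\big)_\delta .$$

Now $\delta-c\equiv\Lambda^2$ and $\sigma\equiv(w-\Lambda)^2$ modulo $4$. Also $K\Lambda\equiv\Lambda^2$ and $w\Lambda\equiv0$ modulo $2$. These give $\varepsilon(K)\,i^{\,\delta-c-K\Lambda}=(-1)^{(w^2+Kw)/2}$. The residue theorem finishes the proof. ∎

**Proposition 7.2.** *If $k(K)=0$, then*
$$2^{1-n}[y^\ell]\big(e^{(K-\Lambda)h/2}Z|_{\eta=0}\big)_\delta=\operatorname*{res}_{y=0}R_K\,\frac{dy}y .$$

*Proof.* Multiply both sides by $2^{n-1}$. On the left, substitute $K^2=\chi_h-c$ and $\Lambda^2=4\ell-\delta+2K\Lambda-4\chi_h+c$ in Corollary 6.2. On the right, substitute the value of $n$ in (7.1). Absorb any $\delta$-th power of a series by rescaling $h$. Each side then takes the form
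$$[y^\ell]\ C^\ell\,e^{f_0+f_1\chi_h+f_2c+f_3K\Lambda}\Big(e^{(K-\Lambda)h/2+f_4Kh+f_5\Lambda h+f_6h^2}\Big)_\delta ,$$
with universal series $C\in1+y\mathbb Q[[y]]$ and $f_i\in y\mathbb Q[[y]]$.

Write the coefficient as a residue and use $y/C$ as the new variable. This removes $C^\ell$, and the Jacobian is absorbed into $f_0$. So we may assume $C=1$ on both sides. It remains to show that the two lists $f_0,\dots,f_6$ agree.

Suppose they agree modulo $y^\ell$, where $\ell\ge1$. Let $d_i$ be the differences of their $y^\ell$-coefficients.

Witten's formula is known for $K3$, $K3\#\overline{\mathbb{CP}}{}^2$ and the elliptic surface $E(3)$ [KM1, FS3]. These manifolds have simple type and $c\le3$. By Theorem 6.3 and Lemma 7.1, both lists therefore compute their Donaldson invariants. Their basic classes are $\pm K$, where $K$ is zero, the exceptional class and the fiber class respectively.

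In each row of the table below, choose $\Lambda$ with the stated value of $K\Lambda$ and with $\ell(K)=\ell$. To do so, choose $\Lambda_0$ with the stated pairing, together with a hyperbolic pair $e_1,e_2$ orthogonal to $K$ and $\Lambda_0$. Then take $\Lambda=\Lambda_0+e_1+me_2$ for suitable $m$, and $w=\Lambda+K$. Since $we_2=1$ and $n>0$, the triple is admissible.

For $K\ne0$ we have $\ell(-K)=\ell+K\Lambda<\ell$, so $-K$ contributes equally to both computations. Subtracting the two computations gives
$$\Big(\big(d_0+d_1\chi_h+d_2c+d_3K\Lambda+d_4Kh+d_5\Lambda h+d_6h^2\big)e^{(K-\Lambda)h/2}\Big)_\delta=0 .$$

| $X$ | $K\Lambda$ | $\delta$ | $n$ | Consequence |
|---|---|---|---|---|
| $K3$ | $0$ | $0$ | $\ell+1$ | $d_0+2d_1+2d_2=0$ |
| $K3\#\overline{\mathbb{CP}}{}^2$ | $-1$ | $0$ | $\ell+1$ | $d_0+2d_1+3d_2-d_3=0$ |
| $K3\#\overline{\mathbb{CP}}{}^2$ | $-3$ | $0$ | $\ell$ | $d_0+2d_1+3d_2-3d_3=0$ |
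| $E(3)$ | $-1$ | $0$ | $\ell+1$ | $d_0+3d_1+3d_2-d_3=0$ |
| $K3\#\overline{\mathbb{CP}}{}^2$ | $-2$ | $1$ | $\ell$ | $d_4K+d_5\Lambda=0$ |
| $K3$ | $0$ | $2$ | $\ell$ | $d_6=0$ |

The first four rows give $d_0=d_1=d_2=d_3=0$. The last two rows use the preceding ones, and they give $d_4=d_5=d_6=0$. Induction on $\ell$ completes the proof. ∎

## 8. Proofs of the main theorems

We use two blow-up formulas. Let $\hat X=X\#\overline{\mathbb{CP}}{}^2$, with exceptional class $e$.

**Seiberg–Witten invariants** [FS2, OS]. For odd $\nu$ with $k(K+\nu e)\ge0$, we have $SW_{\hat X}(K+\nu e)=SW_X(K)$. SW simple type is preserved by blowing up.

**Donaldson invariants** [FS1]. For $\zeta\in\mathrm{Sym}(H_0\oplus H_2)(X)$,
$$D^{w+e}_{\hat X}(\zeta\exp(ze))=D_X^w\big(\zeta\,S(x,z)\big),\qquad S=e^{-xz^2/6}\sigma_{\rm W}(z)=z-\tfrac x{3!}z^3+\cdots .$$
Here $\sigma_{\rm W}$ is the Weierstrass function with $g_2=4(x^2/3-1)$ and $g_3=(8x^3-36x)/27$. Thus $g_2^3-27g_3^2=16(x^2-4)$ and $S(2,z)=e^{-z^2/2}\sinh z$. As noted in [FS1], simple connectivity is not needed.

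In particular, after $m+1$ blow-ups,
$$D^w_X(\zeta x^m)=(-1)^mD^{w+e_0+\dots+e_m}(\zeta\,e_0e_1^3\cdots e_m^3), \tag{8.1}$$
and the class $w+e_0+\dots+e_m$ is good.

### Proof of Theorem 3

By (8.1), it suffices to determine $D^w(h^\delta)$ for good $w$ on blow-ups of $X$. Choose $\Lambda$ with $\Lambda^2$ large, and apply (6.2) and the Seiberg–Witten blow-up formula. ∎

### Proof of Theorem 1

For admissible $(w,\Lambda,\delta)$, Theorem 6.3, Proposition 7.2 and Lemma 7.1 give
$$\frac{D^w(h^\delta)}{\delta!}-(\mathcal W^w_0)_\delta=-\operatorname*{res}_{\theta=0}R\,d\theta . \tag{8.2}$$
Let $\Lambda$ vary in a coset $\Lambda_0+4H^2(X;\mathbb Z)$. The signs $\varepsilon(K)$ are then constant. Since $G(0)=3$, the right side of (8.2) is $3^n$ times a polynomial in $\Lambda$. The left side does not depend on $\Lambda$.

Take $\Lambda=\Lambda_0+4r\alpha$ with $\alpha^2>0$, and let $r\to\infty$. Then $n\to\infty$, so the polynomial tends to zero along this ray. It must therefore vanish on the ray. Hence **both sides of (8.2) are zero.**

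So, for good $w$ and $\delta\equiv-w^2-3\chi_h\pmod 4$, we have $D^w(h^\delta)/\delta!=(\mathcal W_0^w)_\delta$. Under a blow-up,
$$\mathcal W_0^{w+e}(h+ze)=\mathcal W_0^w(h)\,S(2,z).$$
Now (8.1) gives, for every $w$,
$$\frac{D^w(h^dx^m)}{d!}=2^m(\mathcal W_0^w)_d\qquad\text{whenever }d+2m\equiv-w^2-3\chi_h\pmod4 . \tag{8.3}$$
All other invariants vanish by definition, and $\mathcal W_0^w$ has the parity of $w^2+\chi_h$. Both claims follow. ∎

### Proof of Theorem 2

We cancel the terms with $k>0$ in (6.2) by inserting a harmonic polynomial in the exceptional classes. Put $\omega_d(z_1,z_2)=\operatorname{Im}(z_1+iz_2)^d$ and
$$\omega=\omega_2(z_1,z_2)\,\omega_{14}(z_3,z_4)-\omega_6(z_1,z_2)\,\omega_{10}(z_3,z_4).$$
This polynomial is harmonic, has degree $16$, and is odd in each variable. The values we need are:

| $d$ | $2$ | $6$ | $10$ | $14$ |
|---|---|---|---|---|
| $\omega_d(1,1)$ | $2$ | $-8$ | $32$ | $-128$ |
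| $\omega_d(3,1)=\omega_d(1,3)$ | $6$ | $936$ | $-7584$ | $-9784704$ |

For a vector $\nu$ of odd integers, put $\operatorname{sg}(\nu)=\prod_i(-1)^{(\nu_i-1)/2}$. With $\mathsf q$ a formal variable, the table shows that
$$\sum_{\nu\in(2\mathbb Z+1)^4}\operatorname{sg}(\nu)\,\omega(\nu)\,\mathsf q^{\sum(\nu_i^2-1)/8}=\kappa\,\mathsf q+O(\mathsf q^2),\qquad\kappa\ne0. \tag{8.4}$$
For any harmonic polynomial $\Omega$ and any power series $F$,
$$\Omega(\partial_z)\big(e^{\alpha|z|^2}F\big)\big|_{z=0}=\Omega(\partial_z)F\big|_{z=0}. \tag{8.5}$$
This holds because multiplication by $|z|^2$ is adjoint to the Laplacian.

Let $w$ be good. Let $X'$ be the blow-up of $X$ at $4N$ points, and put $w'=w+\sum e_i$ and $h'=h+\sum z_ie_i$. Let $\Omega$ be the product of $N$ copies of $\omega$ in separate variables. Take $\Lambda\in H^2(X;\mathbb Z)$ with large square. Apply $\Omega(\partial_z)|_{z=0}$ to formula (6.2) for $X'$ in degree $\delta+16N$.

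*The Seiberg–Witten side.* The term for $K'=K+\sum\nu_ie_i$ depends on $\nu$ in only three ways: through $|\nu|^2$, through the sign $\operatorname{sg}(\nu)$, and through a factor $\exp(\alpha|z|^2+\beta\,\nu\cdot z)$. Here $\alpha,\beta$ are universal series, by Corollary 6.2. By (8.5), the last factor becomes $\beta^{16N}\Omega(\nu)$.

By (8.4), the sum over $\nu$ with fixed $j=\sum(\nu_i^2-1)/8$ vanishes for $j<N$. But $k(K')=k(K)-j\le N-j$. So all terms with $k(K')>0$ cancel.

Hence (8.2) holds on $X'$ after applying $\Omega(\partial_z)|_{z=0}$. Its right side vanishes by the same variation of $\Lambda$ as before. Using (8.4) and (8.5) once more, we obtain
$$\frac{D^{w'}_{X'}(\Omega(e)h^\delta)}{\delta!}=\Big(\Omega(\partial_z)\mathcal W_0^{w'}(h')\big|_{z=0}\Big)_\delta=(2^{-12}\kappa)^N(\mathcal W^w_N)_\delta . \tag{8.6}$$

*The Donaldson side.* By the blow-up formula, each copy of $\omega$ inserts the polynomial
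$$p(x)=\omega(\partial_z)\prod_{i=1}^4S(x,z_i)\Big|_{z=0}.$$
By (8.5) we may replace $S$ by $\sigma_{\rm W}$. So $p$ has weight $12$, and it is a linear combination of $g_2^3$ and $g_3^2$.

Near $x=2$, the theta expansion expresses $\sigma_{\rm W}$ as $\sinh z-\mathsf q\sinh3z+O(\mathsf q^2)$, up to a Gaussian factor and rescalings that tend to $1$. Here $\mathsf q$ is the nome, and
$$\mathsf q\sim\frac{g_2^3-27g_3^2}{1728\,g_2^3}\sim\frac{x^2-4}{256}.$$
By (8.4), $p=2^{-4}\kappa\,\mathsf q+O(\mathsf q^2)$. Hence $p$ is a multiple of the discriminant, and $p=2^{-12}\kappa\,(x^2-4)$.

Equation (8.6) now reads $D^w((x^2-4)^Nh^\delta)/\delta!=(\mathcal W_N^w)_\delta$. The hypothesis on $N$ is preserved by blowing up, and $\mathcal W^w_N$ is again multiplied by $S(2,z)$. So (8.1) gives (8.3) for every $w$, with $(x^2-4)^N$ inserted on the left and $\mathcal W^w_N$ on the right. This proves both formulas.

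The final assertions follow because the functions $e^{Kh}$ are linearly independent. ∎

### Proof of Theorem 4

Let $\mathcal S$ be the series in the statement, and assume it is nonzero. Its order $r$ at the origin has the parity of $c$. A blow-up raises both $r$ and $c$ by one. So we may assume that $X$ has four disjoint exceptional spheres.

Let $\Lambda_0$ be a sum of at most three of their classes, with $\Lambda_0^2+c\equiv0\pmod4$. Then $w+\Lambda_0$ is good, and we may take $\delta=0$. The residue in (8.2) vanishes for all $\Lambda\in\Lambda_0+4H^2(X;\mathbb Z)$ of large square. This set is Zariski dense. So, with $g=G/3$,
$$\operatorname*{res}_{\theta=0}\ g^{\chi_h+(c+\Lambda^2)/4-1}(\sinh\theta)^{2-c}\tanh\theta\;\mathcal S(-\theta\Lambda)\,d\theta=0 \tag{8.7}$$
for every real class $\Lambda$.

Apply (8.7) to further blow-ups, with classes $\Lambda+\sum j_ie_i$. It follows that (8.7) remains true when the integrand is multiplied by any polynomial in the functions
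$$m_j=g^{(1-j^2)/4}\,\frac{\sinh j\theta}{j\sinh\theta}.$$
In terms of $\rho=g-1=\frac23\sinh^2\theta$,
$$m_3=1-\rho^2+2\rho^3+\cdots,\qquad m_5=1-\tfrac{39}5\rho^2+\tfrac{134}5\rho^3+\cdots .$$
So for each integer $a\ge0$ other than $1$, some polynomial in $m_3,m_5$ has leading term $\rho^a$.

Suppose $r=c-4-2a$ with $a\geq0$. Take the term of lowest degree in $\Lambda$ in (8.7). It shows that
$$g^{\chi_h+c/4-1}(\sinh\theta)^{2-c}\tanh\theta\;\theta^r\,d\theta$$
has zero residue, even after multiplication by any of these polynomials. This form has a pole of order exactly $2a+1$.

If $a\ne1$, multiplying by a polynomial with leading term $\rho^a$ leaves a simple pole, a contradiction. If $a=1$, the residue of the form itself is
$$\tfrac23\big(\chi_h+\tfrac c4-1\big)+\tfrac{2-c}6-\tfrac13=\tfrac23(\chi_h-1)\neq0,$$
again a contradiction. Hence $r\ge c-2$.

Finally, a nonzero sum of at most $2b$ distinct exponentials vanishes to order at most $2b-1$. So $c-2\le2b-1$, which is the stated inequality. ∎
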